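\documentclass[11pt,a4paper,leqno]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\He}{Hess}
\DeclareMathOperator{\tr}{tr}

\title{Optimal log-Sobolev inequalities for the $\varphi^4_2$ and $\varphi^4_3$ measures}
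\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bauerschmidt and Dagallier proved that the $\varphi^4_2$ and $\varphi^4_3$ measures with bounded
susceptibility $\chi$ satisfy a log-Sobolev inequality for the $L^2$ gradient, uniformly in the lattice spacing
and the volume. Under the same assumption and with the same uniformity, we determine how much smaller the
Dirichlet form can be made. In dimension three the gradient can be measured in $H^{-\sigma}$ for every $\sigma<1$.
More precisely, for quasi-concave $W$, the form with mobility $W(1-\Delta)^{-1}$ is allowed if and only if
$\int_1^\infty W(r)r^{-2}\,dr<\infty$. In dimension two the endpoint $H^{-1}$ is allowed, as for the free field.
We also improve the dependence of the constant on $\chi$ from $\exp(-O(\chi))$ to the surface order
$\exp(-O(\chi^{(d-1)/d}))$.

The proof couples two stochastic localisation processes through a common Brownian motion. This turns the relative
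entropy into a quartic polynomial of the displacement, in which the counterterms are cancelled by It\^o's formula.
\end{abstract}

\section{The $\varphi^4_d$ measure and its Dirichlet forms}

Fix $d\in\{2,3\}$ and $0<\epsilon\leq 1\leq L$ with $L/\epsilon$ an integer, and let $\Lambda=\epsilon\Z^d/L\Z^d$.
For functions on $\Lambda$ write $\int f=\epsilon^d\sum_x f(x)$, $(f,g)=\int fg$, and $|f|_p=(\int|f|^p)^{1/p}$.
Gradients, Hessians, kernels of operators, and Brownian motions on $\R^\Lambda$ all refer to this inner product.
A translation invariant kernel is identified with a function of one variable, and $\star$ is convolution.
With $\Delta^\epsilon f(x)=\epsilon^{-2}\sum_{i,\pm}[f(x\pm\epsilon e_i)-f(x)]$, set
\begin{equation}
 A=1-\Delta^\epsilon,\qquad C_s=(A+s)^{-1}\quad(s\geq0).
\end{equation}
Given $\lambda>0$ and $\mu\in\R$, the regularised $\varphi^4_d$ measure is $\nu(d\varphi)\propto e^{-U(\varphi)}d\varphi$, where
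\begin{equation}\label{e:U}
 U(\varphi)=\int\Big[\frac12\varphi(-\Delta^\epsilon\varphi)+\frac\lambda4\varphi^4+\frac{\mu+a^\epsilon}{2}\varphi^2\Big],
 \qquad a^\epsilon=-3\lambda C_0(0)+6\lambda^2|C_0|_3^3 .
\end{equation}
This is the normalisation of \cite{BD} with $m^2=1$. Its expectation is written $\avg{\cdot}$, and its
susceptibility is $\chi=\int\avg{\varphi_0\varphi_x}\,dx$.

Call $W:[1,\infty)\to[1,\infty)$ a \emph{weight} if $W(1)=1$, $W$ is nondecreasing, and $W(r)/r$ is nonincreasing.
The main examples are $W(r)=r^\sigma$ with $\sigma\in[0,1]$. Each weight defines a Dirichlet form
\begin{equation}
 D_W(F)=\big\langle(\nabla F,W(A)^{-1}\nabla F)\big\rangle ,
\end{equation}
which belongs to the reversible dynamics
$d\varphi=-W(A)^{-1}\nabla U(\varphi)\,dt+\sqrt2\,W(A)^{-1/2}dB$.
The choice $W=1$ gives the dynamical $\varphi^4_d$ model. Powers $W(r)=r^\sigma$ give the stochastic quantisation
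equations of the type introduced by Jona-Lasinio and Mitter \cite{JM}, and $W(r)=r$ gives the Cameron--Martin
geometry of the free field. Let $\gamma_W$ be the best constant in
\begin{equation}\label{e:lsi}
 \ent_\nu(F):=\avg{F\log F}-\avg F\log\avg F\leq\frac{2}{\gamma_W}D_W(\sqrt F),\qquad F\geq0 .
\end{equation}
The larger $W$ is, the stronger the inequality.

For $W=1$, Bauerschmidt and Dagallier \cite[Theorem 1.1 (i)]{BD} bounded the log-Sobolev constant from below in terms of
$\lambda$, $\mu$, and an upper bound on $\chi$. Their proof uses the Polchinski equation criterion of \cite{BB} and gives
$\gamma_1\geq e^{-K(1+\chi)}$ with $K=K(\lambda,\mu)$. That theorem is the basis of the proofs of ergodicity in infinite volume up to
the critical point in \cite{BDW} for $d=2$ and \cite{PW} for $d=3$. The method also produces Lipschitz transport
maps \cite{Sh}, and was recently extended to other potentials in \cite{ABBD}. These results for the
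$\varphi^4_d$ measures concern the $L^2$ geometry. For the free field, on the other hand, Gross's inequality
holds with $W(r)=r$, a gain of one derivative. Our main result says exactly how much of this gain survives
the interaction. Define
\begin{equation}
 J(W)=\begin{cases}1&(d=2),\\[2pt] \displaystyle 1+\int_1^{\epsilon^{-2}}\frac{W(r)}{r^2}\,dr&(d=3).\end{cases}
\end{equation}

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$, $\lambda>0$, and $\mu\in\R$.

(i) For each $\bar\chi<\infty$ there is $K=K(\lambda,\mu,\bar\chi)$ such that, for all $\epsilon$ and $L$ with
$\chi\leq\bar\chi$ and all weights $W$,
\begin{equation}\label{e:main1}
 \frac{1}{K\,J(W)}\leq\gamma_W\leq\frac{K}{J(W)} .
\end{equation}

(ii) There is $K=K(\lambda,\mu)$ such that, for all $\epsilon$, $L$ and all weights $W$, one has $\chi\leq KL^d$ and
\begin{equation}\label{e:main2}
 \gamma_W\geq\frac{1}{J(W)}\exp\big[-K(1+\chi)^{(d-1)/d}\big].
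\end{equation}
The same lower bound, with $\chi$ still the zero field susceptibility, holds for the measure proportional to
$e^{(h,\varphi)}\nu(d\varphi)$, for every $h\in\R^\Lambda$.
\end{theorem}

Since $J(1)\leq2$, the case $W=1$ contains \cite[Theorem 1.1 (i)]{BD}. The assumption on $\chi$ in item (i) is
necessary, because $\gamma_W\leq1/\chi$ for every weight. Item (i) has the following consequences. They hold uniformly in $L$ in the
whole high temperature phase, and for all $\lambda$ and $\mu$ when $L$ is fixed.
\begin{enumerate}
\item For $d=3$, the inequality \eqref{e:lsi} is uniform in $\epsilon$ if and only if $\int_1^\infty W(r)r^{-2}dr<\infty$.
For $W(r)=r^\sigma$, the constant $\gamma_W$ is comparable to $\max\{1-\sigma,(1+\log\epsilon^{-1})^{-1}\}$.
\item For $d=2$, it is uniform in $\epsilon$ with $W(r)=r$. In neither dimension can one have $W(r)/r\to\infty$:
linear test functions would then give $\avg{\varphi_0^2}=o(C_0(0))$ as $\epsilon\to0$, contradicting \eqref{e:SminusC} below.
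\item In both dimensions, the law of the restriction of $\varphi$ to the hyperplane $\{x_1=0\}$ satisfies a uniform
log-Sobolev inequality for the $L^2$ gradient of that hyperplane. Indeed, take $W(r)=r^{3/4}$ and use that
$L^{-1}\sum_{p_1\in(2\pi/L)\Z}(1+p_1^2)^{-3/4}$ is bounded.
\end{enumerate}

Item (ii) gives $\gamma_1\geq e^{-O(L^{d-1})}$ at every temperature. For $d=3$ this matches the upper bound $e^{-cL^2}$
on the spectral gap of the continuum dynamics at low temperature, proved by Chandra, Gunaratnam, and Weber
\cite[Corollary 1.3]{CGW} for large dyadic $L$. In this sense the power of $\chi$ in \eqref{e:main2} is optimal.
When the critical point is approached from high temperature one expects a polynomial dependence on $\chi$, and this is not proved here.

The main step is the inequality at large mass with an arbitrary external field. In place of a lower bound on the
Hessian of the renormalised potential, we use two exact identities for a coupling (Section~\ref{sec:criterion}),
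whose terms are estimated in Section~\ref{sec:UV}. The coupling is built from Eldan's stochastic localisation \cite{El},
which is equivalent to the Polchinski flow \cite{BBD}. Driving two such processes by one Brownian motion is
an idea used in \cite{EMZ,KL}, and proofs of functional inequalities through the F\"ollmer drift appear in \cite{Le}.
The identities are close to the variational method of Barashkov and Gubinelli \cite{BG,BG2}, where the logarithmic
counterterm is likewise absorbed by completing a square. As in \cite{BD}, the external field is handled by the correlation inequality of
Ding, Song, and Sun \cite{DSS}. In Section~\ref{sec:IR} the large mass is removed by the entropic stability argument of
Chen and Eldan \cite{CE}, applied on successively finer grids of walls; see \cite{Ma} for surface order bounds for
discrete spins. The upper bound in \eqref{e:main1} comes from testing with Wick cubes, which Hairer used to show that the
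$\varphi^4_3$ measure is singular with respect to its smooth shifts (see \cite{FP}).

From now on, $a\lesssim b$ means $a\leq Kb$, where $K$ denotes a constant that depends only on $\lambda$ and $\mu$ and may vary
between occurrences. Inequalities between kernels are entrywise, and $\preceq$ is the order of quadratic forms.

\section{Coupling identities for the log-Sobolev inequality}\label{sec:criterion}

For $u:\Lambda\to[0,\infty)$ and $h\in\R^\Lambda$, define the probability measure
\begin{equation}
 \nu_{u,h}(d\varphi)\propto\exp\Big[-\frac12\int u\varphi^2+(h,\varphi)\Big]\nu(d\varphi),
\end{equation}
and let $S_u(x,y)$ be the two-point function of $\nu_{u,0}$. A number $s$ in place of $u$ denotes a constant function,
so that $\chi=\int S_0$. We use the following known inequalities.

\begin{proposition}\label{prop:corr}
(i) For all $u$ and $h$, one has $0\leq\cov_{\nu_{u,h}}(\varphi_x,\varphi_y)\leq S_u(x,y)$.

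(ii) If $u\leq v$, then $S_v\leq S_u\leq S_v+S_v(v-u)S_u$, where $v-u$ acts by multiplication.

(iii) The fourth cumulant $U_4$ of $\nu_{u,0}$ is nonpositive. Moreover, with $S=S_u$,
\begin{multline}\label{e:skeleton}
 -U_4(x_1,\dots,x_4)\geq6\lambda\int\prod_{i=1}^4S(x_i,z)\,dz\\
 -18\lambda^2\sum\iint S(x_i,z)S(x_j,z)S(z,z')^2S(z',x_k)S(z',x_l)\,dz\,dz',
\end{multline}
where the sum is over the three pairings $\{i,j\},\{k,l\}$ of $\{1,2,3,4\}$.
\end{proposition}

Item (i) is the inequality of \cite{DSS} in the form \cite[Proposition 2.4]{BD}. The first bound in (ii) is the second
Griffiths inequality. The second is of Simon--Lieb type. It follows from the Gaussian inequality \cite{Ne,BFS}, which states that
$\nu_{v,0}(\varphi_x\Phi)\leq\int S_v(x,z)\,\nu_{v,0}(\nabla_z\Phi)\,dz$ for polynomials $\Phi$ with nonnegative coefficients,
on expanding $\Phi=\varphi_y\exp[\frac12\int(v-u)\varphi^2]$ in a power series. Item (iii) consists of the Lebowitz inequality and the
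second order skeleton inequality of Brydges, Fr\"ohlich, and Sokal \cite{BFS}.

Fix $s_0\geq1$ and $h\in\R^\Lambda$, and write $\nu_{s_0,h}\propto e^{-V}d\varphi$. Let $G$ be smooth with bounded Hessian,
and let $\tilde\nu\propto e^{G}\nu_{s_0,h}$. Let $(B_s)_{s\geq s_0}$ be a Brownian motion in $\R^\Lambda$ with $B_{s_0}=0$ and
natural filtration $(\cF_s)$. For a random field $Z$, write
\begin{equation}
 Z_s=\E_sZ=\E[Z|\cF_s],\qquad\|Z\|_p=\Big(\E\int|Z|^p\Big)^{1/p},\qquad\|Z\|=\|Z\|_2 .
\end{equation}

Let $\pi$ be either $\nu_{s_0,h}$ or $\tilde\nu$, and $\pi^{s,y}\propto\exp[-\frac12(s-s_0)|\varphi|_2^2+(y,\varphi)]\pi$.
The stochastic localisation of $\pi$ is the solution of
\begin{equation}\label{e:SL}
 dy_s=\pi^{s,y_s}(\varphi)\,ds+dB_s,\qquad y_{s_0}=0 .
\end{equation}
We recall its standard properties \cite{El,EM,BBD}. The equation has a unique global strong solution. It has the law of
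$((s-s_0)\varphi+B'_s)_s$, where $\varphi\sim\pi$ is independent of the Brownian motion $B'$. Thus $\lim_{s\to\infty}y_s/s$ has
law $\pi$, and its conditional law given $\cF_s$ is $\pi^{s,y_s}$. Denote this limit by $Y$ when $\pi=\nu_{s_0,h}$ and by $X$ when
$\pi=\tilde\nu$, with the same $B$ in both cases. If $\Sigma_s$ is the conditional covariance of $Y$ given $\cF_s$, then
\begin{equation}\label{e:Sigma}
 dY_s=\Sigma_s\,dB_s,\qquad\Sigma_s+\int_{s_0}^s\Sigma_r\Sigma_r\,dr\ \text{ is a martingale},\qquad0\leq\Sigma_s\leq S_s ,
\end{equation}
the last property by Proposition~\ref{prop:corr} (i).

Let $\cZ$ be the space of $\cF_\infty$-measurable random fields $Z$ with finite moments of all orders and $N(Z)<\infty$, where
\begin{equation}
 N(Z)=\int_{s_0}^\infty\|Z-Z_s\|^2\,ds,\qquad\text{and set}\qquad\cQ(Z)=N(Z)+\E\big(Z,\He V(Y)Z\big).
\end{equation}
Since all moments are finite, the local martingales below are martingales.

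\begin{theorem}\label{thm:identities}
The displacement $Z=X-Y$ belongs to $\cZ$. With $H$ the relative entropy of $\tilde\nu$ with respect to $\nu_{s_0,h}$,
\begin{align}
 H&=\frac12\cQ(Z)+\lambda\,\E\int YZ^3+\frac\lambda4\|Z\|_4^4,\label{e:idH}\\
 \E(\nabla G(X),Z)&=\cQ(Z)+3\lambda\,\E\int YZ^3+\lambda\|Z\|_4^4 .\label{e:idG}
\end{align}
\end{theorem}

\begin{proof}
Shift time so that it starts at $0$. Let $\tilde V=V-G$, let $n$ be the number of sites, and let
$N_R=\int_0^R(\E_R-\E_s)\,ds$, a symmetric operator on square integrable fields.
Integration by parts under the conditional law of $Y$ gives
\begin{equation}\label{e:ibp}
 \E_R\nabla V(Y)+RY_R-y_R=0,\qquad R\Sigma_R=\mathrm{id}-\cov(Y,\nabla V(Y)\,|\,\cF_R).
\end{equation}
By \eqref{e:SL}, the first identity reads $N_RY=B_R-\E_R\nabla V(Y)$. In the same way $N_RX=B_R-\E_R\nabla\tilde V(X)$.
The Brownian motion cancels in the difference:
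\begin{equation}\label{e:NZ}
 N_RZ=\E_R\Xi,\qquad\Xi=\nabla V(Y)-\nabla\tilde V(X).
\end{equation}
As $\E(Z,N_RZ)=\int_0^R\|Z_R-Z_s\|^2ds$ increases to $N(Z)$, we obtain $N(Z)=\E(Z,\Xi)<\infty$. Therefore
$\E(\nabla G(X),Z)=N(Z)+\E(Z,\nabla V(X)-\nabla V(Y))$, and expanding the polynomial $\nabla V$ around $Y$ gives \eqref{e:idG}.

Let $\mathfrak h$ denote differential entropy and $\xi$ an independent standard Gaussian vector. By \cite{GSV},
$\frac12\int_0^R\|Y-Y_s\|^2ds=\mathfrak h(Y+R^{-1/2}\xi)-\mathfrak h(R^{-1/2}\xi)$, and the first entropy on the right tends to
$\mathfrak h(Y)$ as $R\to\infty$. On the other hand, the second identity in \eqref{e:ibp} gives
\[
 \int_0^R\|Y-Y_s\|^2ds=\E(Y,N_RY)+R\,\E\tr\Sigma_R=\E(Y,N_RY)+n+o(1).
\]
The same holds for $X$. Subtracting and using \eqref{e:NZ},
\[
 2\mathfrak h(X)-2\mathfrak h(Y)=\E(X+Y,\Xi)=\E\big(Z,\nabla V(Y)+\nabla\tilde V(X)\big)=2\E(Z,\nabla V(Y))-N(Z),
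\]
where the middle step uses $\E(Y,\nabla V(Y))=\E(X,\nabla\tilde V(X))=n$. Consequently
\[
 H=\mathfrak h(Y)-\mathfrak h(X)+\E[V(X)-V(Y)]=\tfrac12N(Z)+\E\big[V(X)-V(Y)-(\nabla V(Y),Z)\big],
\]
and expanding $V$ gives \eqref{e:idH}.
\end{proof}

The form $\cQ$ also controls the conditional covariance from below.

\begin{lemma}\label{lem:CR}
Let $Z\in\cZ$ and $s\geq s_0$, and let $f$ be an $\cF_s$-measurable field with finite moments. Then
\begin{equation}
 2\E(f,Z)-\E(f,\Sigma_sf)\leq\cQ(Z)+(s-s_0)\|Z\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $z_r=f+\int_s^rZ_t\,dt$. By \eqref{e:Sigma}, the drift of $(z_r,\Sigma_rz_r)$ is
$2(Z_r,\Sigma_rz_r)-|\Sigma_rz_r|_2^2\leq|Z_r|_2^2$. Hence, for $T>0$ and $R=s+T$,
\[
 \E(z_R,\Sigma_Rz_R)\leq\E(f,\Sigma_sf)+\int_s^R\|Z_r\|^2dr .
\]
Put $\mathsf H=\He V(Y)+s-s_0$. The Cram\'er--Rao inequality for the conditional law of $Y$ gives
$\Sigma_R\succeq(T+\E_R\mathsf H)^{-1}\succeq T^{-1}-T^{-2}\E_R\mathsf H$. With $v=z_R/T$ and $\bar Z=T^{-1}\int_s^RZ_r\,dr$, it follows that
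\[
 \E(z_R,\Sigma_Rz_R)\geq2\E(f,Z)+T\|\bar Z\|^2-\E(v,\mathsf Hv).
\]
A mean minimises the square distance, so $\int_s^R\|Z_r\|^2dr-T\|\bar Z\|^2=\int_s^R\|Z_r-\bar Z\|^2dr\leq N(Z)$.
Thus $2\E(f,Z)-\E(f,\Sigma_sf)\leq N(Z)+\E(v,\mathsf Hv)$. Finally $\|v-Z\|_4\to0$ as $T\to\infty$.
\end{proof}

\section{Bound on the coupling at large mass}\label{sec:UV}

\subsection{Statement of the result}

Throughout this section $\tau=s/s_0$, and $\rho$ is a measurable function on $[1,\infty)$ with
\begin{equation}\label{e:rho}
 \tfrac14\tau^{-1/4}\leq\rho(\tau)\leq\tfrac12,\qquad\int_1^\infty\rho(\tau)\,\tau^{(d-5)/2}\,d\tau\leq2 .
\end{equation}
The choice $\rho=\frac14\tau^{-1/4}$ is always allowed, and $\rho=\frac12$ is allowed when $d=2$.
For $Z\in\cZ$, write $dZ_s=\zeta_s\,dB_s$. For random operators let $\|\zeta\|^2=\E\iint\zeta(x,y)^2dx\,dy$.
In products with operators, fields act by multiplication. Define
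\begin{equation}
 \cE_s=\|(A+s)^{1/2}\zeta_s\|^2,\qquad\cA=\big(Z_{s_0},(A+s_0)Z_{s_0}\big)+\int_{s_0}^\infty\rho(\tau)\,\cE_s\,ds .
\end{equation}

\begin{proposition}[Large mass, all external fields]\label{prop:UV}
There are $K_1$ and $s_1\geq1$, depending only on $\lambda$ and $\mu$, such that the following holds for all $s_0\geq s_1$, with
$\delta=K_1s_0^{-1/2}\leq\frac12$. For all $h$, $G$, and $\rho$, the displacement $Z=X-Y$ satisfies
\begin{equation}\label{e:UV}
 \frac{1-\delta}{2}\cA+\frac{\lambda}{16}\|Z\|_4^4\;\leq\;H\;\leq\;\E(\nabla G(X),Z)-\frac{1-\delta}{2}\cA .
\end{equation}
Moreover, $S_{s_0}\preceq(1-\delta)^{-1}C_{s_0}$.
\end{proposition}

The proof is by continuity in $s_0$. We assume for now that
\begin{equation}\label{e:hyp}
 S_s\preceq(1+s^{-1/4})C_s\qquad\text{for all }s\geq s_0,
\end{equation}
and remove this assumption in Section~\ref{sec:conclusion}. Until then $Z$ is any element of $\cZ$, and
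\begin{equation}
 \cM=|Y_{s_0}Z_{s_0}|_2^2+\int_{s_0}^\infty\|Y_s\zeta_s\|^2ds,\qquad\cB=\cA+3\lambda\cM .
\end{equation}
Here $\cM<\infty$ by the Doob and Burkholder--Davis--Gundy inequalities. The two estimates needed are the following.

\begin{lemma}\label{lem:Q}
Under \eqref{e:hyp}, $\cQ(Z)\geq(1-Ks_0^{-1/2})\cB$.
\end{lemma}

\begin{lemma}\label{lem:cubic}
Under \eqref{e:hyp}, $|\E\int YZ^3|\leq\Gamma\|Z\|_4^2$, where $\Gamma=\cM^{1/2}+Ks_0^{-1/4}\cA^{1/2}$.
\end{lemma}

\subsection{It\^o expansion}

Distribute the counterterms over the scales by setting
\begin{equation}
\begin{gathered}
 \eta_s=C_0(0)-C_s(0),\qquad\alpha_s=6\lambda^2\int\big[C_0(x)^3-3C_0(x)C_s(x)^2+2C_s(x)^3\big]dx,\\
 b_s=\mu-1-3\lambda\eta_s+\alpha_s .
\end{gathered}
\end{equation}
Then $\He V(Y)=A+s_0+3\lambda Y^2+b_\infty$. As $\partial_sC_s=-C_s\star C_s$,
\begin{equation}\label{e:alphadot}
 \dot\eta_s=|C_s|_2^2=:\beta_s,\qquad\dot\alpha_s=36\lambda^2\int(C_0-C_s)(x)\,C_s(x)\,(C_s\star C_s)(x)\,dx\geq0 .
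\end{equation}
By Lemma~\ref{lem:gauss}, $\eta_s\lesssim s^{1/2}$ for $s\geq1$, and hence $b_s\geq-Ks^{1/2}$. Let
$q_s(x)=\int\Sigma_s(x,y)^2dy$ and $e_s(x)=\int(\Sigma_s-C_s)(x,y)^2dy$.
By \eqref{e:Sigma}, $q_s\leq|S_s|_2^2$. So \eqref{e:hyp}, Parseval's identity, and Lemma~\ref{lem:gauss} give
\begin{equation}\label{e:q}
 q_s\leq(1+3s^{-1/4})\beta_s,\qquad q_s+e_s\lesssim\beta_s\lesssim s^{d/2-2}\leq s^{-1/2}.
\end{equation}
The lower bound on $\rho$ gives
\begin{equation}\label{e:Alow}
 \cA\geq s_0|Z_{s_0}|_2^2+\frac{s_0}{4}\int_{s_0}^\infty\tau^{3/4}\|\zeta_s\|^2ds,
\end{equation}
from which
\begin{equation}\label{e:basic}
 \|Z\|^2\leq\frac{4\cA}{s_0},\qquad\|Z-Z_s\|^2\leq\frac{4\cA}{s_0}\tau^{-3/4},\qquad
 \int_{s_0}^\infty s^{-1/4}\|\zeta_s\|\,ds\leq4s_0^{-1/4}\cA^{1/2}.
\end{equation}
The It\^o product rule at each site shows that, for $s_0\leq s\leq\infty$,
\begin{equation}\label{e:product}
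 Y_sZ_s=I_s+\int_{s_0}^sZ_t\,dY_t,\qquad\|I_s\|\leq\cM^{1/2}+Ks_0^{-1/4}\cA^{1/2}.
\end{equation}
Indeed, $I_s$ is the sum of $Y_{s_0}Z_{s_0}+\int_{s_0}^sY_t\,dZ_t$, whose norm is at most $\cM^{1/2}$, and of the
covariation $\int_{s_0}^s\int\zeta_t(x,y)\Sigma_t(x,y)\,dy\,dt$, which is bounded using \eqref{e:q} and \eqref{e:basic}.

Now apply It\^o's formula to $(Z_s,(A+s_0+3\lambda Y_s^2+b_s)Z_s)$ and add $N(Z)=\int_{s_0}^\infty(s-s_0)\|\zeta_s\|^2ds$. This gives
\begin{multline}\label{e:ito}
 \cQ(Z)=\big(Z_{s_0},(A+s_0+b_{s_0})Z_{s_0}\big)+3\lambda\cM
 +\int_{s_0}^\infty\Big[\cE_s+b_s\|\zeta_s\|^2+12\lambda\,\E\tr\big(\zeta_s^TY_sZ_s\Sigma_s\big)\\
 +3\lambda\,\E\int Z_s^2(q_s-\beta_s)+\dot\alpha_s\|Z_s\|^2\Big]ds .
\end{multline}
All terms are absolutely integrable, since $\beta_s$ and $\dot\alpha_s$ are integrable at fixed $\epsilon$.
Let $T_s=\|C_s^{1/2}Y_sZ_s\Sigma_s\|^2$. The trace term is bounded in absolute value by
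\[
 12\lambda(\cE_sT_s)^{1/2}\leq(1-\rho)\cE_s+36\lambda^2(1+2\rho)T_s,
\]
because $(1-\rho)^{-1}\leq1+2\rho$. By \eqref{e:Alow}, the two terms containing $b$ contribute at least $-Ks_0^{-1/2}\cA$. Thus
\begin{equation}\label{e:Qlow}
 \cQ(Z)\geq(1-Ks_0^{-1/2})\cB+\int_{s_0}^\infty\Big[3\lambda\,\E\int Z_s^2(q_s-\beta_s)
 +\dot\alpha_s\|Z_s\|^2-36\lambda^2(1+2\rho)T_s\Big]ds .
\end{equation}
In proving Lemma~\ref{lem:Q} we may assume $\cQ(Z)\leq\cB$, and we do so in the next two subsections.

\subsection{Order 1 term}

Let $\Lambda^*$ be the dual torus, $\theta(p)$ the eigenvalue of $-\Delta^\epsilon$ at $p\in\Lambda^*$, and $g_p=1+\theta(p)+s$.
With $\nabla_i^\epsilon$ the forward difference quotient,
\[
 |\nabla^\epsilon(Ze^{ip\cdot x})|_2^2=\sum_i\cos(\epsilon p_i)|\nabla_i^\epsilon Z|_2^2+\theta(p)|Z|_2^2 .
\]
All other terms in $\cQ$ are sums over single sites. Therefore
\[
 \cQ(Z\cos p\cdot x)+\cQ(Z\sin p\cdot x)\leq\cQ(Z)+\theta(p)\|Z\|^2 .
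\]
Apply Lemma~\ref{lem:CR} to $Z\cos p\cdot x$ with $f=g_pZ_s\cos p\cdot x$, do the same with the sine, and add:
\[
 2g_p\|Z_s\|^2-g_p^2\,\E\iint Z_s(x)Z_s(y)\Sigma_s(x,y)\cos(p\cdot(x-y))\,dx\,dy\leq\cB+g_p\|Z\|^2 .
\]
Multiply by $L^{-d}g_p^{-3}$ and sum over $p$. Since $L^{-d}\sum_pg_p^{-2}=\beta_s$ and $g_p\geq s$,
\[
 \E\iint Z_s(x)Z_s(y)\Sigma_s(x,y)C_s(x,y)\,dx\,dy\geq\beta_s\big(\|Z_s\|^2-\|Z-Z_s\|^2-\cB/s\big).
\]
The kernel $\Sigma_s(x,y)C_s(x,y)$ is symmetric and nonnegative, so replacing $Z_s(x)Z_s(y)$ by $Z_s(x)^2$ can only increase
the left-hand side. With $k_s(x)=\beta_s-\int\Sigma_s(x,y)C_s(x,y)\,dy$, we conclude from \eqref{e:basic} that
\[
 \E\int Z_s^2k_s\leq\beta_s\big(\|Z-Z_s\|^2+\cB/s\big)\lesssim s_0^{-3/2}\tau^{-5/4}\cB .
\]
Now $e_s=q_s-\beta_s+2k_s$. Using first $e_s\geq0$ and then $q_s-\beta_s\leq3s^{-1/4}\beta_s$, we obtain
\begin{equation}\label{e:order1}
 \E\int Z_s^2(q_s-\beta_s)\geq-Ks_0^{-3/2}\tau^{-5/4}\cB,\qquad\E\int Z_s^2e_s\lesssim s_0^{-3/2}\tau^{-3/4}\cB .
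\end{equation}

\subsection{Order 2 terms}

We claim that
\begin{equation}\label{e:order2}
 T_s\lesssim s_0^{-3/2}\tau^{(d-5)/2}\cB,\qquad
 36\lambda^2T_s\leq\dot\alpha_s\|Z_s\|^2+Ks_0^{-3/2}\tau^{-17/16}\cB .
\end{equation}
For any random field $\Psi$, by $C_s\preceq1/s$ and \eqref{e:q},
\begin{equation}\label{e:crude}
 \|C_s^{1/2}\Psi\Sigma_s\|^2\leq s^{-1}\E\int\Psi^2q_s\lesssim s^{d/2-3}\|\Psi\|^2 .
\end{equation}
By \eqref{e:product}, $\|Y_sZ_s\|^2\lesssim\cB+s^{1/2}\|Z\|^2\lesssim\tau^{1/2}\cB$. This proves the first claim.

For the second, introduce the intermediate scale $r=s_0\tau^{1/2}$ and the field $w=\int_r^sC_t\,dB_t$.
It is Gaussian, independent of $\cF_r$, and has covariance $C_r-C_s$. By \eqref{e:product},
\[
 Y_sZ_s-Z_rw=I_s+\int_{s_0}^rZ_t\,dY_t+\int_r^sZ_t(\Sigma_t-C_t)\,dB_t+\int_r^s(Z_t-Z_r)C_t\,dB_t .
\]
Up to constants, the squared norms of the four terms are at most
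\[
 \cB,\qquad r^{1/2}\|Z\|^2,\qquad\int_r^s\E\int Z_t^2e_t\,dt,\qquad s^{1/2}\|Z-Z_r\|^2 .
\]
Each of these is $\lesssim\tau^{1/4}\cB$, by \eqref{e:basic} and \eqref{e:order1}. So \eqref{e:crude} gives
\begin{equation}\label{e:err1}
 \|C_s^{1/2}(Y_sZ_s-Z_rw)\Sigma_s\|^2\lesssim s_0^{-3/2}\tau^{-5/4}\cB .
\end{equation}
Next we replace $\Sigma_s$ by $C_s$. By independence, $\E\int Z_r^2w^4\leq3\eta_s^2\|Z\|^2\lesssim\tau\cB$.
By \eqref{e:q}, \eqref{e:basic}, and \eqref{e:order1},
\[
 \E\int Z_r^2e_s^2\lesssim s^{-1/2}\,\E\int Z_s^2e_s+s^{-1}\|Z-Z_r\|^2\lesssim s_0^{-2}\tau^{-5/4}\cB .
\]
The Cauchy--Schwarz inequality then gives
\begin{equation}\label{e:err2}
 \|C_s^{1/2}Z_rw(\Sigma_s-C_s)\|^2\leq s^{-1}\E\int Z_r^2w^2e_s\lesssim s_0^{-2}\tau^{-9/8}\cB .
\end{equation}
The remaining term $T_s^0=\|C_s^{1/2}Z_rwC_s\|^2$ is explicit:
\[
 T_s^0=\E\iint Z_r(x)Z_r(y)\,(C_r-C_s)(x,y)\,C_s(x,y)\,(C_s\star C_s)(x,y)\,dx\,dy\leq\frac{\dot\alpha_s}{36\lambda^2}\|Z_s\|^2 .
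\]
Here we used Young's inequality, $0\leq C_r-C_s\leq C_0-C_s$, \eqref{e:alphadot}, and $\|Z_r\|\leq\|Z_s\|$.
This is the step that needs the coefficient $6\lambda^2$ in \eqref{e:U}.
By \eqref{e:err1} and \eqref{e:err2}, $(\sqrt{T_s}-\sqrt{T_s^0})^2\lesssim s_0^{-3/2}\tau^{-9/8}\cB$.
Since $T_s-T_s^0\leq2\sqrt{T_s}\,|\sqrt{T_s}-\sqrt{T_s^0}|$ and $T_s\lesssim s_0^{-3/2}\tau^{-1}\cB$, the second claim follows.

\begin{proof}[Proof of Lemma~\ref{lem:Q}]
By \eqref{e:order1} and \eqref{e:order2}, the integral in \eqref{e:Qlow} is at least
\[
 -Ks_0^{-1/2}\cB\int_1^\infty\big[\tau^{-5/4}+\tau^{-17/16}+\rho(\tau)\tau^{(d-5)/2}\big]d\tau .
\]
The last integral is bounded by \eqref{e:rho}.
\end{proof}

\subsection{Cubic term}

\begin{proof}[Proof of Lemma~\ref{lem:cubic}]
Let $t_j=2^js_0$ and $\Psi_j=\int_{t_j}^{t_{j+1}}Z_t\,dY_t$. By \eqref{e:product},
\[
 \E\int YZ^3=\E\int I_\infty Z^2+\sum_{j\geq0}\E\int\Psi_jZ^2,
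\]
and the first term is at most $\|I_\infty\|\,\|Z\|_4^2$ in absolute value. The Burkholder--Davis--Gundy inequality and \eqref{e:q} give
$\|\Psi_j\|_4\lesssim t_j^{1/4}\|Z\|_4$. Since $\E_{t_j}\Psi_j=0$, H\"older's inequality and \eqref{e:basic} give
\[
 \Big|\E\int\Psi_jZ^2\Big|=\Big|\E\int\Psi_j(Z-Z_{t_j})(Z+Z_{t_j})\Big|\lesssim s_0^{-1/4}2^{-j/8}\cA^{1/2}\|Z\|_4^2 .
\]
Summing over $j$ completes the proof.
\end{proof}

\subsection{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:UV}]
Assume \eqref{e:hyp} and let $Z=X-Y$. We have $\frac83\Gamma^2\leq\frac{17}{6}\cM+Ks_0^{-1/2}\cA$, and $\frac{17}{6}<3$.
So Lemma~\ref{lem:Q} provides $K_1$ and $s_1$ such that, if $s_0\geq s_1$,
\begin{equation}\label{e:coercive}
 \cQ(Z)-\tfrac83\lambda\Gamma^2\geq(1-\delta)\cA .
\end{equation}
Increase $s_1$ so that also $\delta\leq\frac12$ and $(1-\delta)^{-1}<1+s_0^{-1/4}$ for all $s_0\geq s_1$.
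With $z=\|Z\|_4^2$, Theorem~\ref{thm:identities} and Lemma~\ref{lem:cubic} give
\begin{align*}
 H&\geq\tfrac12\cQ(Z)-\lambda\Gamma z+\tfrac14\lambda z^2\geq\tfrac12\cQ(Z)-\tfrac43\lambda\Gamma^2+\tfrac1{16}\lambda z^2,\\
 \E(\nabla G(X),Z)-H&\geq\tfrac12\cQ(Z)-2\lambda\Gamma z+\tfrac34\lambda z^2\geq\tfrac12\cQ(Z)-\tfrac43\lambda\Gamma^2 .
\end{align*}
With \eqref{e:coercive}, this is \eqref{e:UV}.

Take now $h=0$ and $G=(f,\varphi)$, so that $Z_{s_0}=\E Z=\nu_{s_0,f}(\varphi)$. By \eqref{e:UV},
$(f,Z_{s_0})\geq(1-\delta)(Z_{s_0},(A+s_0)Z_{s_0})$. The Cauchy--Schwarz inequality then gives
$(f,Z_{s_0})\leq(1-\delta)^{-1}(f,C_{s_0}f)$. Letting $f\to0$ along a ray, we find
\begin{equation}\label{e:improved}
 S_{s_0}\preceq(1-\delta)^{-1}C_{s_0}.
\end{equation}

It remains to prove \eqref{e:hyp} for $s_0=s_1$. At fixed $\epsilon$ and $L$, the Brascamp--Lieb inequality gives
$S_s\preceq(A+s+b_\infty)^{-1}$ for large $s$, so \eqref{e:hyp} holds for some $s_0$.
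Since $S_s$ is continuous in $s$, there is a smallest $s_0\geq s_1$ for which it holds.
At that value, \eqref{e:improved} is strictly stronger than the bound required in \eqref{e:hyp}.
By continuity again, the smallest value must be $s_1$.
\end{proof}

\section{Removal of the additional mass}\label{sec:IR}

\subsection{Statement of the result}

Fix $h$ and a smooth $F>0$ that is constant outside a compact set. Let $\varphi\sim\nu_{0,h}$, and let $(B_r)_{r\geq0}$ be an
independent Brownian motion. For $u:\Lambda\to[0,\infty)$, let $\mathcal G_u$ be generated by the observations
$r\varphi_x+B_r(x)$ with $x\in\Lambda$ and $r\leq u(x)$. The conditional law of $\varphi$ given $\mathcal G_u$ is $\nu_{u,y}$, where
$y_x=h_x+u(x)\varphi_x+B_{u(x)}(x)$. Define
\begin{equation}
 \cH(u)=\E\ent_{\nu_{u,y}}(F).
\end{equation}
Then $\cH(0)=\ent_{\nu_{0,h}}(F)$, and $\cH$ is nonincreasing in $u$ by Jensen's inequality.

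\begin{proposition}\label{prop:IR}
With $s_1$ as in Proposition~\ref{prop:UV}, $\cH(0)\leq\exp[K(1+\chi)^{(d-1)/d}]\,\cH(s_1)$.
\end{proposition}

The starting point is the following instance of the argument of \cite{CE}.

\begin{lemma}\label{lem:CE}
Let $\dot u_t=\one_{\Pi_t}$, where $t\mapsto\Pi_t\subset\Lambda$ is piecewise constant. Then, for almost all $t$,
\begin{equation}
 \frac{d}{dt}\cH(u_t)\geq-\kappa_t\cH(u_t),\qquad\kappa_t=\max_{x\in\Pi_t}\int_{\Pi_t}S_{u_t}(x,y)\,dy .
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu^t$ be the conditional law given $\mathcal G_{u_t}$, and $c_t=\one_{\Pi_t}\cov_{\nu^t}(F,\varphi)$.
By the filtering equation, the martingale $M_t=\nu^t(F)$ has quadratic variation $|c_t|_2^2\,dt$. Hence
$\frac{d}{dt}\cH(u_t)=-\frac12\E[|c_t|_2^2/M_t]$.
If $f$ is supported in $\Pi_t$, then Proposition~\ref{prop:corr} (i) and the Schur test show that $(f,\varphi)$ has variance at most
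$\kappa_t|f|_2^2$ under every linear tilt of $\nu^t$. So $\log\nu^t(e^{(f,\varphi-\nu^t(\varphi))})\leq\frac12\kappa_t|f|_2^2$.
The entropy inequality gives $(f,c_t)\leq\ent_{\nu^t}(F)+\frac12\kappa_tM_t|f|_2^2$. Optimising over $f$ yields
$|c_t|_2^2\leq2\kappa_tM_t\ent_{\nu^t}(F)$.
\end{proof}

The choice $\Pi_t=\Lambda$ gives $\cH(0)\leq e^{s_1\chi}\cH(s_1)$, which is enough for Theorem~\ref{thm:main} (i).
To reach surface order we first add mass on walls, and this requires more information on the two-point function.

\subsection{Estimates of the two-point function}

Let $|x|$ be the sup-distance from $0$ on the torus, and $\bar S(t)=\epsilon^{d-1}\sum_{x:\,x_1=t}S_0(x)$ for $t\in\epsilon\Z/L\Z$.

\begin{lemma}\label{lem:S}
(i) $0\leq S_0-S_{s_1}\lesssim1$. In particular $\chi\lesssim L^d$.

(ii) For $s\geq s_1$ and $w>0$, one has $\int_{|x|\geq w}S_s\lesssim(sw)^{-2}$ and $\int_{|x|\geq2}S_s\lesssim s^{-3}$.

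(iii) $\bar S(t)$ is nonincreasing in $|t|$, and $\bar S(0)\leq\chi/r+r/2$ for $1\leq r\leq L$.
\end{lemma}

\begin{proof}
Note first that Proposition~\ref{prop:UV} gives $\chi_s:=\int S_s\leq s^{-1}+2K_1s^{-3/2}$ for $s\geq s_1$.

(i) Use \eqref{e:UV} with $s_0=s_1$, $h=0$, and $G=\frac12s_1|\varphi|_2^2$, so that $X\sim\nu$. It gives
$\cA+\|Z\|_4^4\lesssim|\E(Y,Z)|+\|Z\|^2$. Write $Z^x=Z(\cdot+x)$. Since $Y_{s_1}=0$, the bounds \eqref{e:q} and \eqref{e:basic} imply
\[
 |\E(Y,Z^x)|\leq\int_{s_1}^\infty\|\Sigma_s\|\,\|\zeta_s\|\,ds\lesssim L^{d/2}\cA^{1/2}.
\]
Also $\|Z\|^2\leq L^{d/2}\|Z\|_4^2$. Thus $\cA+\|Z\|_4^4\lesssim L^d$, and
\[
 L^d(S_0-S_{s_1})(x)=\E(Y,Z^x)+\E(Y,Z^{-x})+\E(Z,Z^x)\lesssim L^d .
\]

(ii) Let $\psi(t)=t^2(t^2-\epsilon^2)$, which is nonnegative and nondecreasing on $\{0,\epsilon,2\epsilon,\dots\}$. Put
$M_2(s)=\int|x_1|^2S_s(x)\,dx$ and $M_4(s)=\int\psi(|x_1|)S_s(x)\,dx$. The bound $U_4\leq0$ gives $-\partial_sS_s\leq S_s\star S_s$.
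Since $S_s$ is even and $\frac12[\psi(a+b)+\psi(a-b)]=\psi(a)+\psi(b)+6a^2b^2$, it follows that
\[
 -\dot M_2\leq2\chi_sM_2,\qquad-\dot M_4\leq2\chi_sM_4+6M_2^2 .
\]
At fixed $\epsilon$ and $L$, and for large $R$, dropping the quartic term and using Griffiths' inequality gives
\[
 S_R\leq(A+b_\infty+R)^{-1}=R^{-1}-R^{-2}(A+b_\infty)+O(R^{-3}).
\]
Hence $\limsup R^2M_2(R)\leq2$ and $R^2M_4(R)\to0$ as $R\to\infty$. As $\exp(2\int_s^R\chi_r\,dr)\lesssim(R/s)^2$, Gronwall's lemma yields
$M_2(s)\lesssim s^{-2}$ and then $M_4(s)\lesssim s^{-2}\int_s^\infty r^2M_2(r)^2dr\lesssim s^{-3}$.
Markov's inequality in each coordinate gives the claim.

(iii) This is the transfer matrix form of Gaussian domination \cite{FSS}; we include it to cover odd $n=L/\epsilon$.
We may assume $n\geq2$. We have $\bar S(t)=\avg{\Phi_0\Phi_t}$ with $\Phi_t=L^{-(d-1)/2}\epsilon^{d-1}\sum_{x_1=t}\varphi_x$.
The partition function is $\tr(\mathsf K\mathsf V)^n$. Here the operators act on functions of one slice, $\mathsf V$ is multiplication by a positive function, and
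$\mathsf K$ is convolution with the Gaussian $\exp[-\frac12\epsilon^{d-2}\sum_x\varphi_x^2]$.
With $\mathsf T=\mathsf V^{1/2}\mathsf K\mathsf V^{1/2}\succeq0$,
\[
 \bar S(k\epsilon)=\tr(\Phi\mathsf T^k\Phi\mathsf T^{n-k})/\tr\mathsf T^n .
\]
By the spectral theorem this is convex in $k\in\{0,\dots,n\}$ and symmetric about $n/2$, which gives the monotonicity.
Translating the kernel of one factor $\mathsf K$ inserts a unitary operator into $\tr(\mathsf K^{1/2}\mathsf V\mathsf K^{1/2})^n$, and so cannot
increase the trace. For translations by constant fields, this says
$\avg{e^{a(\Phi_0-\Phi_\epsilon)}}\leq e^{\epsilon a^2/2}$ for all $a$. Thus $\bar S(0)-\bar S(\epsilon)\leq\epsilon/2$, and by convexity
$\bar S(t)\geq\bar S(0)-|t|/2$. Average this over $|t|\leq r$, a set of measure at least $r$.
\end{proof}

\subsection{Localisation on walls}

\begin{proof}[Proof of Proposition~\ref{prop:IR}]
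Let $\ell=(1+\chi)^{1/d}$, so that $\ell\lesssim L$ by Lemma~\ref{lem:S} (i). Choose $\ell_0\in\{L,L/2,L/4,\dots\}$ with
$\ell\wedge L\leq\ell_0<2(\ell\wedge L)$. Let $\ell_j=2^{-j}\ell_0$ for $0\leq j\leq n$, where $\ell_n\in[1,2)$. Define the walls
\[
 \Pi_j(w)=\{x\in\Lambda:\ \operatorname{dist}(x_i,\ell_j\Z)\leq w\text{ for some }i\}.
\]
Let $R=2s_1(1+\chi)^2$ and $w_t=1+(1+t)^{-1/8}$. Starting from $u=0$, run the stages $j=0,\dots,n$ in turn.
In stage $j$, the time $t$ runs over $[0,R]$ and $\dot u=\one_{\Pi_j(w_t)}$.
After stage $j$ we have $u\geq R$ on $\Pi_j(1)$. Since $\Pi_n(1)=\Lambda$, at the end $\cH(u)\leq\cH(s_1)$.
By Lemma~\ref{lem:CE}, it suffices to show that the sum over the stages of $\int_0^R\kappa_t\,dt$ is $\lesssim\ell^{d-1}$.

We first show that, throughout stage $j$,
\begin{equation}\label{e:wall}
 \max_{x,z\in\Lambda}\int_{z+\Pi_j(2)}S_u(x,y)\,dy\lesssim\ell_j^{d-1}.
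\end{equation}
For $j=0$, use $S_u\leq S_0$. The set $z+\Pi_0(2)$ consists of $d$ families of parallel slabs of width $4$ and spacing $\ell_0$.
By Lemma~\ref{lem:S} (iii) with $r=\ell_0$, the integral is $\lesssim\bar S(0)+\chi/\ell_0\lesssim\ell_0^{d-1}$.

For $j\geq1$, the set $\Omega=\Lambda\setminus\Pi_{j-1}(1)$ is a union of boxes of side less than $\ell_{j-1}$ at mutual distance at least $2$,
and $u\geq R\one_{\Omega^c}$. Fix $x$. Let $\Omega_1$ be the union of the boxes at distance less than $2$ from $x$, let
$\Omega_2=\Omega\setminus\Omega_1$, and let $\Omega_3=\{y:|y-x|\geq\ell_{j-1}+4\}$.
Both $\Omega_2$ and $\Omega_3$ are at distance at least $2$ from $\Omega_1\cup\{x\}$.
With $v=R\one_{\Omega_1^c}$, Proposition~\ref{prop:corr} (ii) and its transpose give
\[
 S_v\leq S_R+R\,S_0\one_{\Omega_1}S_R,\qquad S_u\leq S_{R\one_{\Omega^c}}\leq S_v+R\,S_v\one_{\Omega_2}S_0 .
\]
By the first bound and Lemma~\ref{lem:S} (ii), $\int_{\Omega_2\cup\Omega_3}S_v(x,y)\,dy\lesssim(1+R\chi)R^{-3}$. By the second,
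\[
 \int_{\Omega_3}S_u(x,y)\,dy\lesssim(1+R\chi)^2R^{-3}\lesssim1 .
\]
The set $(z+\Pi_j(2))\setminus\Omega_3$ has volume $\lesssim\ell_j^{d-1}$, and $S_u\leq S_{s_1}+K$ by Lemma~\ref{lem:S} (i).
This proves \eqref{e:wall}.

In particular $\kappa_t\lesssim\ell_j^{d-1}$ during stage $j$. For $t\geq2s_1$ we improve this using that the walls shrink.
Let $s=t/2$, $\Pi=\Pi_j(w_t)$, and $\Pi'=\Pi_j(w_s)$. At time $t$ we have $u\geq s$ on $\Pi'$. Thus
Proposition~\ref{prop:corr} (ii) with $v=\max(u,s)$ gives $S_u\leq S_s+sS_s\one_{\Lambda\setminus\Pi'}S_u$.
The distance from $\Pi$ to $\Lambda\setminus\Pi'$ is at least $w_s-w_t\gtrsim t^{-1/8}$.
Let $k$ be the operator with kernel $k(x)=sS_s(x)\one_{|x|\geq w_s-w_t}$, so that $\int k\lesssim t^{-3/4}$ by Lemma~\ref{lem:S} (ii).
Applying the last bound on $S_u$ once in each variable,
\[
 S_u\leq S_s+kS_s+kS_uk\qquad\text{on }\Pi\times\Pi .
\]
With \eqref{e:wall}, this gives $\kappa_t\lesssim t^{-1}+t^{-3/2}\ell_j^{d-1}$.
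So stage $j$ contributes $\int_0^R\kappa_t\,dt\lesssim\ell_j^{d-1}+\log R$.
The sum over $j$ is $\lesssim\ell^{d-1}+(1+\log\ell)^2\lesssim\ell^{d-1}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main} (ii)]
The bound on $\chi$ is Lemma~\ref{lem:S} (i). Write $J=J(W)$ and $W_\epsilon(r)=W(r\wedge\epsilon^{-2})$, which is again a weight. Set
\[
 \rho(\tau)=\frac14\tau^{-1/4}+\frac{W_\epsilon(\tau)}{4J\tau}.
\]
This satisfies \eqref{e:rho}, because $W_\epsilon(\tau)\leq\tau$ and, when $d=3$, $\int_1^\infty W_\epsilon(\tau)\tau^{-2}d\tau\leq J$.
The spectrum of $A$ lies in $[1,13\epsilon^{-2}]$. For $a$ in this interval, $s\geq s_1$, and $\tau=s/s_1$,
\[
 W(a)\leq13\,W_\epsilon(a)\leq13\,W_\epsilon(\tau)\frac{a+\tau}{\tau}\leq52J\rho(\tau)(a+s).
\]
Also $W(a)\leq a+s_1$. By the It\^o isometry, $\E(Z,W(A)Z)\leq52J\cA$ when $s_0=s_1$. So \eqref{e:UV} gives
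\[
 H\leq\E(\nabla G(X),Z)-\frac{\E(Z,W(A)Z)}{208J}\leq52J\,\E\big(\nabla G(X),W(A)^{-1}\nabla G(X)\big).
\]
Take $G=\log F$ with $F$ as in Section~\ref{sec:IR}. Then, for every external field $y$,
\[
 \ent_{\nu_{s_1,y}}(F)\leq208J\,\nu_{s_1,y}\big((\nabla\sqrt F,W(A)^{-1}\nabla\sqrt F)\big).
\]
Average over the random field $y$ in the definition of $\cH(s_1)$. The average of $\nu_{s_1,y}$ is $\nu_{0,h}$, so
Proposition~\ref{prop:IR} gives the claimed inequality for $\nu_{0,h}$ and such $F$. General $F$ follow by approximation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (i)]
The lower bound is contained in (ii). For the upper bound, constants may also depend on $\bar\chi$.
We use two estimates from \cite[Proposition 4.1 and Lemma 4.5 (i)]{BD}. There are $t_0>0$ and a function $p$, independent of $\epsilon$ and $L$,
such that $t^{-2}p(t)$ is integrable on $(0,t_0]$ and
\[
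 |S_{1/t}-C_{1/t}|_1\leq p(t),\qquad|S_{1/t}-C_{1/t}|_\infty\lesssim1\qquad(0<t\leq t_0).
\]
Choosing $t\leq t_0\wedge1$ with $p(t)\leq t/4$ shows $\chi\geq\int S_{1/t}\geq t/4\gtrsim1$.
We may assume $s_1\geq1/t_0$. Then Lemma~\ref{lem:S} (i) and $0\leq C_0-C_{s_1}\leq\eta_{s_1}$ give $|S_0-C_0|_\infty\lesssim1$.
As $|S_0-C_0|_1\leq\bar\chi+1$,
\begin{equation}\label{e:SminusC}
 |S_0-C_0|_q\lesssim1\qquad(1\leq q\leq\infty).
\end{equation}
The log-Sobolev inequality implies $\gamma_W\var(F)\leq D_W(F)$. For $M=\int\varphi$ we have $\var(M)=\chi L^d$ and $D_W(M)=L^d$, so
$\gamma_W\leq1/\chi\lesssim1$. This settles $d=2$.

Let $d=3$. Extend $W$ by $W(r)=r$ on $[0,1]$, and let $\bar W$ be its least concave majorant.
Since $W(r)\leq W(t)(1+r/t)$ for all $r,t>0$, we have $W\leq\bar W\leq2W$, and also $\bar W(r)=r$ on $[0,1]$.
By concavity there is a probability measure $\pi$ on $[1,\epsilon^{-2}]$ with $\bar W(r\wedge\epsilon^{-2})=\int(r\wedge s)\,\pi(ds)$. Then
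\[
 J_\pi:=\int(1+\log s)\,\pi(ds)=\int_1^\infty\frac{\bar W(r\wedge\epsilon^{-2})}{r^2}\,dr\geq\max(1,J-1)\geq\frac J2 .
\]
The operator $P_s=sC_s$ has a nonnegative kernel of integral at most $1$. It satisfies $P_sC_0=C_0-C_s$ and
$\int AP_s\,\pi(ds)\preceq2W(A)$. With $\phi_s=P_s\varphi$, our test function is
\[
 F=\int F_s\,\pi(ds),\qquad F_s=\int_\Lambda\big(\phi_s^3-3\avg{\phi_s^2}\phi_s\big).
\]
Let $g_s$ be the kernel of $P_sS_0$. By \eqref{e:SminusC} and Lemma~\ref{lem:gauss}, for $1\leq s\leq\epsilon^{-2}$,
\begin{equation}\label{e:gs}
 \log s\lesssim1+|g_s|_3^3\lesssim1+\log s,\qquad|g_s|_{5/2}\leq|S_0|_{5/2}\lesssim1 .
\end{equation}

We have $\nabla F_s=3P_s\psi_s$ with $\psi_s=\phi_s^2-\avg{\phi_s^2}$. The Cauchy--Schwarz inequality in each Fourier mode gives
\[
 D_W(F)\leq2\int\avg{(\nabla F_s,(AP_s)^{-1}\nabla F_s)}\,\pi(ds)=18\int\avg{(\psi_s,(C_0-C_s)\psi_s)}\,\pi(ds).
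\]
The kernel $C_0-C_s$ is nonnegative, and $U_4\leq0$ gives $\avg{\psi_s(0)\psi_s(x)}\leq2(P_sg_s)(x)^2$.
By the H\"older and Young inequalities,
\begin{equation}\label{e:DF}
 D_W(F)\leq36L^3\int|C_0-C_s|_3\,|g_s|_3^2\,\pi(ds)\lesssim L^3J_\pi .
\end{equation}

On the other hand, $\avg{F_sM}$ is $L^3$ times the joint cumulant of $\phi_s(0),\phi_s(0),\phi_s(0),M$.
Integrating \eqref{e:skeleton} against three copies of the kernel of $P_s$, and over $x_4$,
\[
 -\avg{F_sM}\geq\chi L^3\Big[6\lambda|g_s|_3^3-54\lambda^2\iint g_s(z)^2S_0(z-z')^2g_s(z')\,dz\,dz'\Big].
\]
By Young's inequality the double integral is at most $|g_s|_{5/2}^3|S_0|_{5/2}^2\lesssim1$. So \eqref{e:gs} gives
$-\avg{FM}\geq\chi L^3(J_\pi/K-K)$ for some $K$. If $J_\pi\geq2K^2$, then
\[
 \var(F)\geq\frac{\avg{FM}^2}{\chi L^3}\gtrsim L^3J_\pi^2,
\]
and \eqref{e:DF} gives $\gamma_W\lesssim1/J_\pi\leq2/J$. Otherwise $J\lesssim1$, and the bound $\gamma_W\lesssim1$ suffices.
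\end{proof}

\appendix
\section{Bounds on Gaussian diagrams}

\begin{lemma}\label{lem:gauss}
For $s\geq1$, one has $\beta_s\lesssim s^{d/2-2}$ and $\eta_s\lesssim s^{1/2}$. If $d=3$, then $|C_0|_{5/2}\lesssim1$ and
\begin{equation}
 \log s\lesssim1+|C_0-C_s|_3^3\lesssim1+\log s\qquad(1\leq s\leq\epsilon^{-2}).
\end{equation}
\end{lemma}

\begin{proof}
Let $|p|$ be the distance from $0$ in $\Lambda^*=\frac{2\pi}{L}\Z^d/\frac{2\pi}{\epsilon}\Z^d$, and $[p]=1+|p|$.
Then $1+\theta(p)$ is comparable to $[p]^2$. Give each point of $\Lambda^*$ mass $L^{-d}$. As $L\geq1$, a ball of radius $r\geq1$ has mass
$\lesssim r^d$, and mass $\gtrsim r^d$ if also $r\leq1/\epsilon$. Summing over dyadic shells, for all $s\geq0$,
\[
 \beta_s=L^{-d}\sum_p(1+\theta(p)+s)^{-2}\lesssim(1+s)^{d/2-2}.
\]
Integrating in $s$ gives the bound on $\eta_s$.

Let $d=3$. The Hausdorff--Young inequality gives $|C_0|_{5/2}^{5/3}\lesssim L^{-3}\sum_p[p]^{-10/3}\lesssim1$.
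The Fourier transform $\hat g(p)$ of $C_0-C_s$ is comparable to $s[p]^{-2}(s+[p]^2)^{-1}$, and
\[
 |C_0-C_s|_3^3=L^{-6}\sum_{p,q}\hat g(p)\hat g(q)\hat g(p-q).
\]
We have $L^{-3}\sum_q[q]^{-2}[p-q]^{-2}\lesssim[p]^{-1}$. Indeed, by symmetry one may restrict to $|q|\leq|p-q|$, where
$[p-q]\gtrsim\max([p],[q])$. So the double sum is $\lesssim L^{-3}\sum_ps[p]^{-3}(s+[p]^2)^{-1}\lesssim1+\log s$.
For the lower bound, keep the terms with $1\leq|p|\leq\sqrt s$ and $|q|\leq|p|$. Each is $\gtrsim|p|^{-6}$, so the double sum is
$\gtrsim L^{-3}\sum_{1\leq|p|\leq\sqrt s}|p|^{-3}\geq K^{-1}\log s-K$.
\end{proof}

\end{document}
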